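\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Round}{\textsf{\textup{Round}}}
\newcommand{\Center}{\textsf{\textup{Center}}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}

\title{Computing Centerpoints in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

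\begin{document}
\maketitle

\begin{abstract}
A centerpoint of $n$ points in $\R^d$ is a point $z$ such that every closed halfspace containing $z$ contains at least $n/(d+1)$ of them. Centerpoints always exist, and it is a long-standing question whether one can be found in time polynomial in both $n$ and $d$. We give a Las Vegas algorithm that finds an exact centerpoint in expected time polynomial in $n$, $d$ and the bit length of the input, together with a certificate of its depth. Earlier polynomial-time algorithms reach depth $\Omega(n/d^2)$, or depth $\Omega(n/d)$ up to an additive error in position.

The algorithm searches for weights whose barycenter is deep. We first show that a bound on kurtosis, which forces cuts to be balanced, leads to a convex program that solves the problem up to a constant factor. This program minimizes the volume of an ellipsoid. Replacing the ellipsoid by a polytope keeps the program convex and removes the loss. A random point of the polytope can be rounded to a simplex around the barycenter, and these simplices serve both as stochastic subgradients and as the certificate.
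\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}\label{sec:intro}

This paper is about \emph{centerpoints}, the standard extension of the median to higher dimensions. We are given points $p_1,\ldots,p_n\in\R^d$, possibly with repetitions. The \emph{depth} of $z\in\R^d$ is the least number of these points in a closed halfspace that contains $z$. Rado~\cite{Rad46} proved that some $z$ has depth at least $n/(d+1)$, and such a point is called a centerpoint. The vertices of a simplex show that the fraction $1/(d+1)$ cannot be improved.

Every halfspace cut through a centerpoint is balanced. This property is used to construct geometric separators~\cite{MTTV97}, and it keeps a centerpoint inside the convex hull of the uncorrupted data when fewer than $n/(d+1)$ points are corrupted. The usual existence proof applies Helly's theorem to a family of $n^{\Theta(d)}$ halfspaces, so it gives an efficient algorithm only in fixed dimension. The following question has been studied since the work of Teng~\cite{Ten91} and of Clarkson, Eppstein, Miller, Sturtivant and Teng~\cite{CEMST96} (see also~\cite{MS10,MMSS17}).
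\begin{quote}
Can a centerpoint be computed in polynomial time when the dimension is part of the input?
\end{quote}
We show that it can, using randomization.

\paragraph{Certificates of Depth.}
Deciding whether a given point is a centerpoint is coNP-complete~\cite{Ten91}, so we cannot expect to search by testing candidates. We look instead for a point that comes with a short proof of its depth. A \emph{certificate of load $\rho$} for $z$ is a list of sets $B_1,\ldots,B_T\subseteq[n]$ such that
\begin{itemize}
\item $z\in\conv\{p_i:i\in B_t\}$ for every $t$, and
\item every index $i\in[n]$ belongs to at most $\rho T$ of the sets.
\end{itemize}
This is a fractional version of a Tverberg partition~\cite{Tve66}. It can be checked by linear programming.

\begin{observation}\label{obs:certificate}
A point with a certificate of load $\rho$ has depth at least $1/\rho$. If $\rho\le (d+1)/n+1/n^2$, the point is a centerpoint.
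\end{observation}
\begin{proof}
Suppose a closed halfspace contains the point and exactly $h$ of the $p_i$. It contains a point indexed by each $B_t$, so $h\rho T\ge T$. If $h<n/(d+1)$, then $h(d+1)\le n-1$. For the stated $\rho$ this gives $h\rho\le(n-1)/n+h/n^2<1$, a contradiction.
\end{proof}

\subsection{Related Work}\label{sec:related}

In the plane, a centerpoint can be found in linear time~\cite{JM94}. In fixed dimension $d\ge3$, Chan~\cite{Cha04} finds a deepest point in expected time $O(n^{d-1})$. When $d$ is part of the input, Meunier, Mulzer, Sarrabezolles and Stein~\cite{MMSS17} placed the problem in $\mathrm{PPAD}\cap\mathrm{PLS}$ through the colorful Carath\'eodory theorem.

Faster algorithms settle for smaller depth. The iterated Radon algorithm of~\cite{CEMST96} reaches depth $\Omega(n/d^2)$ in randomized polynomial time, and Har-Peled and Jones~\cite{HJ20} improved its running time and its constant. Deterministically, Miller and Sheehy~\cite{MS10} reach depth $n/(2(d+1)^2)$ in time $n^{O(\log d)}$, and Mulzer and Werner~\cite{MW13} reach $n/(4(d+1)^3)$ in time $d^{O(\log d)}n$. The closest result we know is due to Cherapanamjeri~\cite{Che24}. In time polynomial in $n$, $d$ and $1/\eps$, that algorithm finds a point which, in each direction, is within $\eps$ of satisfying the condition for depth $\Omega(n/d)$. It uses radial isotropic position to build an approximate separation oracle. We know of no earlier polynomial-time algorithm for exact centerpoints.

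The kurtosis bound in Section~\ref{sec:kurtosis} resembles an idea of Khanna, Padaki and Waingarten~\cite{KPW26}, who learn balanced cuts for nearest neighbor search. They avoid imposing balance directly. Instead they bound the kurtosis of a mean-zero function, enforce that bound in a convex program, and round the solution with a random vector. They need a single balanced cut. We need all cuts through a point to be balanced at once.

Several other ingredients have precedents. The potential in Section~\ref{sec:kurtosis} is the standard one for radial isotropic position~\cite{Bar98,For02,HM13}, and lifting by one dimension to estimate location and scatter together appears in~\cite{KT91}. The correspondence between simplices that contain a point and triangulations of the Gale dual comes from the theory of secondary polytopes~\cite{BFS90,GKZ94}, and our subgradient is essentially the GKZ vector of a triangulation. The log-convexity of volume that we use is closely related to Saroglou's dual form of the log-Brunn--Minkowski inequality~\cite{Sar16}. Claim~\ref{claim:prox} is a discrete form of an estimate of Brezis~\cite{Bre73}, proved in the manner of G\"uler~\cite{Gul91}. We include proofs of the forms that we need.

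\subsection{Our Results}

\begin{theorem}[Main Theorem, informal version of Theorem~\ref{thm:main}]\label{thm:intro}
There is a randomized algorithm which, given $n$ points in $\Q^d$, outputs a centerpoint and a certificate of its depth. The output is always correct, and the expected running time is polynomial in $n$, $d$ and the bit length of the input.
\end{theorem}

No general position assumption is needed. As one consequence, if $n\ge(d+1)f+1$, we can find in expected polynomial time a point that lies in the convex hull of every $n-f$ of the input points. Indeed, a point outside one of these hulls has depth at most $f$. Finding such a point is the local computation required in Byzantine agreement on vectors~\cite{MHVG15}.

\begin{remark}[Scope]
The running time depends on the bit length, and we have not optimized its exponent. The algorithm need not return a deepest point. Its certificate is fractional, so it does not compute a Tverberg partition with $\lceil n/(d+1)\rceil$ parts.
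\end{remark}

\paragraph{Deep Barycenters.}
We search over positive weights on the points and consider their weighted average. We give two ways to choose the weights.
\begin{itemize}
\item \textbf{Depth from Kurtosis (Theorem~\ref{thm:kurtosis}).} For points in general position, a short deterministic algorithm finds weights under which every affine function vanishing at the barycenter has kurtosis $O(d)$. The barycenter then has depth at least $n/(4(d+1))$.
\item \textbf{Depth from Volume (Theorem~\ref{thm:main}).} A one-sided version of the same convex program gives a certificate of load $(d+1)/n+\eps$, in time polynomial in the input size and $1/\eps$. Taking $\eps=1/n^2$ gives Theorem~\ref{thm:intro}.
\end{itemize}

\section{Technical Overview}\label{sec:overview}

Write $D=d+1$ and lift each point to $x_i=(p_i,1)\in\R^D$. For weights $w\in\R_{>0}^n$, let
\[
z(w):=\frac{\sum_i w_ip_i}{\sum_i w_i}.
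\]
If an affine function $\ell$ vanishes at $z(w)$, then the numbers $t_i=w_i\ell(p_i)$ sum to zero. We want weights for which many $t_i$ are nonnegative, for every such $\ell$.

\subsection{Step 1: A Convex Program for Balance}

A vector with mean zero can have very few positive entries only if some of them are very large. This is why a kurtosis bound forces balance in~\cite{KPW26}. In our setting, the share of $\|t\|_2^2$ that coordinate $i$ can carry is at most the leverage score of $w_ix_i$. The scores sum to $D$. They are all equal at a minimizer of
\[
\Phi(w):=\log\det\Big(\sum_i w_i^2x_ix_i^{\top}\Big)-\frac Dn\sum_i\log w_i^2,
\]
which is a convex function of $\log w$. Equal scores give kurtosis at most $D$ and depth at least $n/(2D)$.

\medskip
\noindent\textbf{The loss of a constant factor is real.}
Take the $2d$ points $\pm e_1,\ldots,\pm e_d$ with equal weights, where $d\ge2$. After an arbitrarily small perturbation, the barycenter is still the origin and only one point has a nonnegative first coordinate. The scores remain almost equal, but the depth is $1$, whereas a centerpoint has depth at least $2$. Leverage scores do not distinguish a large positive value from a large negative one. We need a score that does.

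\medskip
\noindent\textbf{From an ellipsoid to a polytope.}
Let $m=n-D$, and let $g_1,\ldots,g_n\in\R^m$ be the rows of a matrix whose columns form a basis of the linear dependencies among the $x_i$. By the Cauchy--Binet formula, $\Phi(w)/2$ equals, up to an additive constant,
\[
\log\vol\Big\{\sum_i\xi_i\,g_i/w_i:\ \|\xi\|_2\le1\Big\}+\frac mn\sum_i\log w_i .
\]
We replace the Euclidean ball in this expression by the simplex. The ellipsoid becomes the polytope $K(w)=\conv\{g_i/w_i:i\in[n]\}$, and we call the new objective $F$. It is still convex in $\log w$.

The gain is that $K(w)$ can be rounded. Draw a uniformly random point of $K(w)$. It lies in a simplex spanned by the origin and $m$ vertices of one facet. Let $B$ be the set of the other $D$ indices. By linear programming duality, the points indexed by $B$ contain $z(w)$ in their convex hull (Lemma~\ref{lem:round}). Moreover, the vector with coordinates $D/n-\Pr[i\in B]$ is a subgradient of $F$ with respect to $-\log w$ (Lemma~\ref{lem:subgradient}). So the probabilities $\Pr[i\in B]$ replace the leverage scores. Minimizing $F$ equalizes them, in an averaged sense where $F$ is not differentiable, and equal probabilities mean load exactly $D/n$.

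\subsection{Step 2: From Noisy Subgradients to an Exact Point}

We can sample from $K(w)$ in polynomial time~\cite{DFK91}, so we can run stochastic subgradient descent without computing any volume. Each step draws a set $B$ and slightly lowers the weights of its members.

A difficulty remains. The set of centerpoints may be a single point, and polynomially many noisy samples cannot in general locate a minimizer to exponential precision. We therefore aim for less than a minimizer. We look for a window of consecutive steps in which the weights move by an exponentially small amount and the sampled subgradients have a polynomially small average. The second property says that the sets in the window have low load. The first says that their simplices pass exponentially close to one point. Since the simplices have rational vertices, they must then have a point in common, and a linear program finds it.

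To obtain such a window, we halve the step size after each phase of polynomially many steps. Lemma~\ref{lem:descent} shows that each halving adds only a small amount to the squared norm of the average subgradient. We can therefore afford polynomially many halvings.

\section{Preliminaries}\label{sec:prelims}

We write $\|\cdot\|$ for the Euclidean norm, $\one_S$ for the indicator vector of $S\subseteq[n]$, and $\one=\one_{[n]}$. Logarithms are natural. Throughout, $D=d+1$ and $m=n-D$. After clearing denominators, the input lies in $\Z^d\cap[-R,R]^d$ for an integer $R\ge1$.

\begin{tcolorbox}[colback=cyan!05]
\begin{problem}[Certified Centerpoint]\label{prob:main}
Given $p_1,\ldots,p_n\in\Z^d\cap[-R,R]^d$ and $\eps>0$ with $1/\eps$ an integer, output:
\begin{itemize}
\item \textbf{Point:} a point $z\in\Q^d$.
\item \textbf{Certificate:} a certificate of load $D/n+\eps$ for $z$.
\end{itemize}
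\end{problem}
\end{tcolorbox}

If $n\le D$, then $z=p_1$ with the single set $\{1\}$ is a solution. We assume $n>D$ from now on. Points are in \emph{general position} if every $D$ of their lifts $x_i=(p_i,1)$ are linearly independent.

\begin{definition}[Gale Vectors]\label{def:gale}
For rational points in general position, let $G\in\Z^{n\times m}$ be a matrix whose columns form a basis of $\{\alpha\in\R^n:\sum_i\alpha_ix_i=0\}$. Its rows $g_1,\ldots,g_n\in\Z^m$ are the \emph{Gale vectors}.
\end{definition}

Such a matrix can be computed in polynomial time. We use two of its properties. First, $\sum_ig_i=0$, because the last coordinate of every $x_i$ is $1$. Second, every $m$ of the Gale vectors are linearly independent. Indeed, if $Gu$ vanishes on $m$ coordinates, then it is a dependency among at most $D$ of the $x_i$, so $Gu=0$ and $u=0$.

For a convex function $F\colon\R^n\to\R$, we write $\partial F(s)$ for the set of subgradients at $s$. Subgradients are \emph{monotone}: $\langle v-v',s-s'\rangle\ge0$ whenever $v\in\partial F(s)$ and $v'\in\partial F(s')$.

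We rely on Helly's theorem, on polynomial-time linear programming~\cite{GLS88}, and on almost uniform sampling from convex bodies in the following form.

\begin{fact}[Dyer, Frieze and Kannan~\cite{DFK91}]\label{fact:sampling}
Let $K\subset\R^m$ be a full-dimensional polytope, given as the convex hull of a list of rational points. Given $\rho\in(0,1)$ and a positive integer $b$, one can generate a random $y\in\Q^m$ in time polynomial in the size of the list, $1/\rho$ and $b$, with the following property. The point $y$ can be coupled with a uniformly random $y^\star\in K$ so that $\|y-y^\star\|\le2^{-b}$ with probability at least $1-\rho$.
\end{fact}

Here linear programming supplies the membership oracle, and $b$ specifies the precision to which the sample is written down.

\section{Depth from Kurtosis: Theorem~\ref{thm:kurtosis}}\label{sec:kurtosis}

This section carries out the moment argument of Section~\ref{sec:overview}. Its algorithm repeatedly lowers the weight of a point whose score is too high. Section~\ref{sec:exact} follows the same plan with a different score and does not depend on the statements proved here.

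\begin{theorem}\label{thm:kurtosis}
Given $n>D$ points of $\Z^d\cap[-R,R]^d$ in general position, one can compute a point of depth at least $n/(4D)$ deterministically, in time polynomial in $n$ and $\log R$.
\end{theorem}

For weights $w\in\R^n_{>0}$, let $M=\sum_iw_i^2x_ix_i^\top$, and let $\sigma_i=w_i^2x_i^\top M^{-1}x_i$ be the leverage score of $i$.

\begin{lemma}[Kurtosis and Balance]\label{lem:kurtosis}
Suppose $\sigma_i\le\sigma$ for all $i$. Let $\ell$ be a nonconstant affine function with $\ell(z(w))=0$, and let $t_i=w_i\ell(p_i)$. Then $t$ has mean zero, its kurtosis $n\sum_it_i^4/\|t\|^4$ is at most $n\sigma$, and it has at least $1/(2\sigma)$ positive entries.
\end{lemma}
\begin{proof}
The mean is zero by the definition of $z(w)$, and $t\ne0$ by general position. Write $\ell(p_i)=\langle\theta,x_i\rangle$. By Cauchy--Schwarz, $t_i^2\le\sigma_i\,\theta^\top M\theta\le\sigma\|t\|^2$, which gives the kurtosis bound. If $t$ has $h$ positive entries, then $\|t\|_1\le2h\|t\|_\infty$ because $t$ has mean zero. Hence
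\[
\|t\|^2\le\|t\|_\infty\|t\|_1\le2h\|t\|_\infty^2\le2h\sigma\|t\|^2. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kurtosis}]
Start from $w=\one$. While some $i$ has $\sigma_i>2D/n$, halve $w_i$. Such a step multiplies $\det M$ by $1-3\sigma_i/4$, so it changes $\Phi$ by at most $(-3/2+\log4)D/n<-D/(10n)$.

By Cauchy--Binet, integrality and general position, $\det M$ is at least the product of the $D$ largest values $w_i^2$. Therefore $\Phi\ge0$ at all times. Initially $\Phi\le D\log(nDR^2)$, so the loop ends after polynomially many steps. We output $z(w)$. Every closed halfspace containing $z(w)$ contains one with $z(w)$ on its boundary, so Lemma~\ref{lem:kurtosis} with $\sigma=2D/n$ gives the depth bound.
\end{proof}

\section{An Exact Algorithm: Theorem~\ref{thm:main}}\label{sec:exact}

\begin{theorem}[Formalization of Theorem~\ref{thm:intro}]\label{thm:main}
There is a randomized algorithm, $\Center$, for Problem~\ref{prob:main} with the following guarantees.
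\begin{itemize}
\item Its output is always a point $z\in\Q^d$ with a certificate of load $D/n+\eps$. In particular, $z$ is a centerpoint when $\eps=1/n^2$.
\item Its expected running time is polynomial in $n$, $d$, $\log R$ and $1/\eps$.
\end{itemize}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:main-proof}

We first state the lemmas that we need and derive the theorem from them. The next two definitions and three lemmas concern rational points $p_1,\ldots,p_n$ in general position, with Gale vectors $g_1,\ldots,g_n$.

\begin{definition}[Polytope and Potential]\label{def:potential}
For $w\in\R^n_{>0}$, let $K(w):=\conv\{g_i/w_i:i\in[n]\}\subset\R^m$. For $s\in\R^n$, let
\[
F(s):=\log\vol K(e^{-s})-\frac mn\sum_is_i,
\]
where the exponential is taken coordinatewise.
\end{definition}

The Gale vectors span $\R^m$ and sum to zero. Hence every vector in $\R^m$ is a nonnegative combination of them, and the origin lies in the interior of $K(w)$.

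\begin{definition}[Rounding]\label{def:round}
For $w\in\R^n_{>0}$ and $y\in\R^m$, consider the vectors $\xi\in\R^n_{\ge0}$ with $\sum_i\xi_ig_i/w_i=y$. Let $\xi(y)$ be the one for which $(\sum_i\xi_i,\xi_1,\ldots,\xi_n)$ is lexicographically smallest. We define
\[
\Round(w,y):=\{i\in[n]:\xi_i(y)=0\}.
\]
\end{definition}

The minimizers of $\sum_i\xi_i$ form a nonempty polytope and $\xi(y)$ is one of its vertices. For rational $w$ and $y$, it can be found in polynomial time by solving $n+1$ linear programs.

\begin{lemma}[Rounding Surrounds the Barycenter, proof in Subsection~\ref{subsec:geometry}]\label{lem:round}
For every $w\in\R^n_{>0}$ and every $y\in\R^m$, we have $z(w)\in\conv\{p_i:i\in\Round(w,y)\}$.
\end{lemma}

\begin{lemma}[Rounding Gives a Subgradient, proof in Subsection~\ref{subsec:geometry}]\label{lem:subgradient}
The function $F$ is convex, and $F(0)-\inf F\le m\log(2m\Gamma)$, where $\Gamma=\max_i\|g_i\|_\infty$. Let $s\in\R^n$ and $w=e^{-s}$, let $y$ be uniform in $K(w)$, and let $B=\Round(w,y)$. Then
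\[
\E\Big[\frac Dn\one-\one_B\Big]\in\partial F(s).
\]
\end{lemma}

\begin{lemma}[Finite Precision, proof in Appendix~\ref{app:precision}]\label{lem:precision}
Given rational $w$ and $\rho\in(0,1)$, one can generate $y\in\Q^m$ such that the distribution of $\Round(w,y)$ is within total variation distance $\rho$ of its distribution for uniform $y\in K(w)$. The time is polynomial in $1/\rho$ and the bit lengths of $G$ and $w$.
\end{lemma}

The next lemma holds for an arbitrary convex function. Note that its bound does not deteriorate when the step sizes become exponentially small in $J$.

\begin{lemma}[Descent with Halving Steps, proof in Subsection~\ref{subsec:descent}]\label{lem:descent}
Let $F\colon\R^n\to\R$ be convex, with $F(0)-\inf F\le\Delta$. Let $J\ge2$, and let $\eta_1\ge1/3$ and $\eta_j\ge\eta_{j-1}/2$ for $2\le j\le J$. Starting from $s=0$, run $J$ phases of $T$ steps each. A step in phase $j$ replaces $s$ by $s-\eta_j\gamma$, where $\gamma$ is a random vector with $\|\gamma\|^2\le n$ whose expectation, given the past, lies in $\partial F(s)$. Let $\bar\gamma$ be the average of the $T$ vectors used in phase $J$. Then
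\[
\E\|\bar\gamma\|^2\le\frac{15(\Delta+nJ)}{T}.
\]
\end{lemma}

The last two lemmas concern the original input $p_1,\ldots,p_n\in\Z^d\cap[-R,R]^d$, which may be degenerate. Set
\[
\delta:=(2n^2R)^{-2n^2}.
\]

\begin{lemma}[Perturbation, proof in Appendix~\ref{app:perturb}]\label{lem:perturb}
In polynomial time one can compute rational points $\tilde p_1,\ldots,\tilde p_n$ in general position with $\|\tilde p_i-p_i\|_\infty\le\delta/4$ for all $i$.
\end{lemma}

\begin{lemma}[Common Point, proof in Appendix~\ref{app:common}]\label{lem:common}
Let $B_1,\ldots,B_T\subseteq[n]$. If some point is at $\ell_\infty$ distance less than $\delta$ from each of the sets $\conv\{p_i:i\in B_t\}$, then these sets have a point in common.
\end{lemma}

We now fix the parameters. The Gale vectors, $K(w)$, $F$ and $\Round$ will all refer to the perturbed points. Let $\Delta=m\lceil\log_2(2m\Gamma)\rceil$. Let $J\ge2$ be the least integer for which
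\begin{equation}\label{eq:parameters}
T:=\frac{60(\Delta+nJ)}{\eps^2}\qquad\text{satisfies}\qquad 2^{-J}\,T\le\frac{\delta}{32R}.
\end{equation}
Both $J$ and $T$ are polynomial in $n$, $\log R$ and $1/\eps$.

\begin{tcolorbox}[colback=red!05]
\begin{center}\textbf{Algorithm:} $\Center(p_1,\ldots,p_n;\eps)$\end{center}
\begin{enumerate}
\item \textbf{Perturb:} Compute $\tilde p_1,\ldots,\tilde p_n$ by Lemma~\ref{lem:perturb}, and compute their Gale vectors.
\item \textbf{Reweight:} Set $w=\one$. For $j=1,\ldots,J$, repeat the following $T$ times.
\begin{enumerate}
\item Generate $y$ by Lemma~\ref{lem:precision} with $\rho=1/(4JT)$, and let $B=\Round(w,y)$.
\item Divide $w_i$ by $1+2^{-j}$ for every $i\in B$.
\end{enumerate}
\item \textbf{Check Load:} Let $B_1,\ldots,B_T$ be the sets drawn when $j=J$. If some index lies in more than $(D/n+\eps)T$ of them, return to Step 2.
\item \textbf{Intersect:} By linear programming, find $z\in\bigcap_{t=1}^T\conv\{p_i:i\in B_t\}$. Output $z$ and $B_1,\ldots,B_T$.
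\end{enumerate}
\end{tcolorbox}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming the lemmas]
We show that Step 4 is always feasible, that Step 3 passes with probability at least $1/2$, and that each attempt takes polynomial time.

\emph{Step 4 is always feasible.} Let $w^t$ be the weights used to draw $B_t$, and let $\tilde z_t$ be the barycenter of the perturbed points under $w^t$. Put $\kappa=2^{-J}T\le1/2$. Every $i$ and $t$ satisfy
\[
(1-\kappa)\,w^1_i\le(1+2^{-J})^{-T}w_i^1\le w^t_i\le w^1_i.
\]
We have $\sum_iw_i^1(\tilde p_i-\tilde z_1)=0$ and $\|\tilde p_i-\tilde z_1\|_\infty\le4R$. Therefore, by~\eqref{eq:parameters},
\[
\|\tilde z_t-\tilde z_1\|_\infty=\frac{\big\|\sum_i(w_i^t-w_i^1)(\tilde p_i-\tilde z_1)\big\|_\infty}{\sum_iw_i^t}\le\frac{4R\kappa}{1-\kappa}\le\frac\delta4 .
\]
By Lemma~\ref{lem:round}, $\tilde z_t\in\conv\{\tilde p_i:i\in B_t\}$. So $\tilde z_1$ is within distance $\delta/2$ of $\conv\{p_i:i\in B_t\}$ for every $t$, and Lemma~\ref{lem:common} shows that these hulls intersect. Together with Step 3, this proves that the output is a certificate of load $D/n+\eps$. For $\eps=1/n^2$, Observation~\ref{obs:certificate} shows that $z$ is a centerpoint.

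\emph{Step 3 passes with probability at least $1/2$.} Consider first an idealized run of Step 2 in which every $y$ is exactly uniform in $K(w)$. Let $\eta_j=\log(1+2^{-j})$, so that $\eta_1\ge1/3$ and $\eta_j\ge\eta_{j-1}/2$. Define a vector $s$, initially $0$, and update it in each step of phase $j$ by
\[
s\leftarrow s-\eta_j\gamma,\qquad\text{where}\quad\gamma=\frac Dn\one-\one_B.
\]
By induction, $w$ is always a positive multiple of $e^{-s}$. Multiplying $w$ by a scalar only rescales $K(w)$ and does not change the distribution of $B$. So by Lemma~\ref{lem:subgradient}, the conditional expectation of $\gamma$ lies in $\partial F(s)$. Also $\|\gamma\|^2\le n$. Lemma~\ref{lem:descent} and~\eqref{eq:parameters} give $\E\|\bar\gamma\|^2\le\eps^2/4$, so $\|\bar\gamma\|\le\eps$ with probability at least $3/4$. Index $i$ lies in exactly $(D/n-\bar\gamma_i)T$ of the sets $B_1,\ldots,B_T$, so Step 3 passes in this event.

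By Lemma~\ref{lem:precision}, the actual run can be coupled with the idealized run so that all $JT$ sets agree with probability at least $3/4$. The actual run therefore passes with probability at least $1/2$.

\emph{Running time.} Each weight is a product of at most $JT$ factors of the form $2^j/(2^j+1)$ with $j\le J$, so it has polynomial bit length. Each attempt thus takes polynomial time, and the expected number of attempts is at most $2$. The linear program in Step 4 has at most $d+nT$ variables and integer coefficients bounded by $R$.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:round} and~\ref{lem:subgradient}}\label{subsec:geometry}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
The vector $\xi(y)$ minimizes $\sum_i\xi_i$ subject to $\xi\ge0$ and $\sum_i\xi_ig_i/w_i=y$. By duality and complementary slackness, there is $u\in\R^m$ with $\langle u,g_i\rangle\le w_i$ for all $i$, and with equality whenever $\xi_i(y)>0$. So $\lambda:=w-Gu$ is nonnegative and vanishes outside $\Round(w,y)$. Since $Gu$ is a dependency among the $x_i$, we have $\sum_i\lambda_ix_i=\sum_iw_ix_i$. The last coordinate of this identity gives $\sum_i\lambda_i=\sum_iw_i>0$. The other coordinates then give $z(w)=\sum_i\lambda_ip_i/\sum_i\lambda_i$.
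\end{proof}

To prove Lemma~\ref{lem:subgradient}, we show that the rounding rule triangulates $K(w)$. For a set $S\subseteq[n]$ of size $m$, define an open cone and a simplex inside it by
\[
C_S:=\Big\{\sum_{i\in S}\xi_ig_i:\ \xi_i>0\Big\},\qquad
Q_S(w):=\Big\{\sum_{i\in S}\xi_ig_i/w_i:\ \xi_i>0,\ \sum_{i\in S}\xi_i\le1\Big\}.
\]
The cone does not depend on $w$. For every $w$ we have $Q_S(w)\subseteq K(w)\cap C_S$, and
\begin{equation}\label{eq:simplex}
\vol Q_S(e^{-s})=\frac{|\det G_S|}{m!}\,e^{\langle\one_S,s\rangle},
\end{equation}
where $G_S$ is the submatrix of $G$ with rows in $S$. Let $W\subset\R^m$ be the union of the hyperplanes spanned by $m-1$ Gale vectors. (When $m=1$, this is $\{0\}$.)

\begin{claim}\label{claim:triangulation}
For each $w\in\R^n_{>0}$ there is a family $\mathcal T$ of $m$-element subsets of $[n]$ such that:
\begin{itemize}
\item The cones $C_S$ for $S\in\mathcal T$ are disjoint and cover $\R^m\setminus W$.
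\item For $S\in\mathcal T$ and $y\in C_S$, we have $\Round(w,y)=[n]\setminus S$.
\item For $S\in\mathcal T$, we have $K(w)\cap C_S=Q_S(w)$.
\end{itemize}
\end{claim}
\begin{proof}
Call $h\in\R^n$ \emph{improving} if $\sum_ih_ig_i/w_i=0$ and $(\sum_ih_i,h_1,\ldots,h_n)$ is lexicographically negative. Call $S\subseteq[n]$ \emph{admissible} if no improving vector is nonnegative on all of $[n]\setminus S$.

Let $\xi\ge0$ and $y=\sum_i\xi_ig_i/w_i$. We claim that $\xi=\xi(y)$ if and only if the support of $\xi$ is admissible. If $\xi\ne\xi(y)$, then $\xi(y)-\xi$ is improving and is nonnegative outside the support of $\xi$. Conversely, if $h$ is improving and nonnegative outside the support of $\xi$, then adding a small positive multiple of $h$ to $\xi$ gives a better representation of $y$.

The Gale vectors indexed by an admissible set are linearly independent. Otherwise there is a nonzero $h$ supported on the set with $\sum_ih_ig_i/w_i=0$, and one of $\pm h$ is improving.

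Let $\mathcal T$ consist of the admissible sets of size $m$. For $S\in\mathcal T$ and $y\in C_S$, the vector $\xi(y)$ is the unique representation of $y$ with support $S$. This proves disjointness and the second item. If $y\notin W$, the support of $\xi(y)$ has at least $m$ elements, so it belongs to $\mathcal T$. This proves the covering property. Finally, since $0\in K(w)$, a point $y$ lies in $K(w)$ exactly when $\sum_i\xi_i(y)\le1$. This proves the third item.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:subgradient}]
Fix $s$, let $w=e^{-s}$, and let $\mathcal T$ be the family from Claim~\ref{claim:triangulation}. The set $W$ has measure zero. So the random set $A=[n]\setminus B$ equals each $S\in\mathcal T$ with probability $\vol Q_S(w)/\vol K(w)$.

Take any $s'\in\R^n$ and let $w'=e^{-s'}$. The simplices $Q_S(w')$ for $S\in\mathcal T$ lie in $K(w')$. They are disjoint, since they lie in disjoint cones. By~\eqref{eq:simplex} and Jensen's inequality,
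\[
\frac{\vol K(w')}{\vol K(w)}\ \ge\ \sum_{S\in\mathcal T}\frac{\vol Q_S(w)}{\vol K(w)}\,e^{\langle\one_S,s'-s\rangle}\ =\ \E\, e^{\langle\one_A,s'-s\rangle}\ \ge\ e^{\langle\E\one_A,\,s'-s\rangle}.
\]
We take logarithms and use $\one_A-\frac mn\one=\frac Dn\one-\one_B$ to obtain
\[
F(s')\ge F(s)+\Big\langle\E\Big[\frac Dn\one-\one_B\Big],\,s'-s\Big\rangle .
\]
This is the subgradient inequality. It holds at every $s$, so $F$ is a supremum of affine functions and is convex.

It remains to bound $F(0)-\inf F$. Given $s$, let $S$ index its $m$ largest coordinates, so that $\langle\one_S,s\rangle\ge\frac mn\sum_is_i$. The determinant of $G_S$ is a nonzero integer. By~\eqref{eq:simplex}, $F(s)\ge-\log m!\ge-m\log m$. On the other hand, $K(\one)\subseteq[-\Gamma,\Gamma]^m$, so $F(0)\le m\log(2\Gamma)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:descent}}\label{subsec:descent}

We compare the random iterates with a deterministic sequence that is used only in the analysis. The \emph{proximal sequence} from $u_0\in\R^n$ with step $\eta>0$ is given by
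\[
u_{t+1}:=\operatorname*{argmin}_{u\in\R^n}\Big\{F(u)+\frac{\|u-u_t\|^2}{2\eta}\Big\},\qquad v_{t+1}:=\frac{u_t-u_{t+1}}{\eta}.
\]
The optimality condition gives $v_{t+1}\in\partial F(u_{t+1})$. The third item of the next claim is the one that lets us change scale: if the sequence starts near a point with a small subgradient, then it reaches a point whose subgradient is almost as small.

\begin{claim}\label{claim:prox}
A proximal sequence has the following properties, for every $T\ge1$.
\begin{enumerate}
\item[(a)] The norms $\|v_1\|,\|v_2\|,\ldots$ are nonincreasing, and $\|v_1\|\le\|v_0\|$ for every $v_0\in\partial F(u_0)$.
\item[(b)] $\|v_T\|^2\le(F(u_0)-\inf F)/(\eta T)$.
\item[(c)] For every $u\in\R^n$ and $v\in\partial F(u)$, we have $\|v_T\|^2\le\|v\|^2+\|u_0-u\|^2/(\eta T)^2$.
\end{enumerate}
\end{claim}
\begin{proof}
Monotonicity gives $\langle v_t-v_{t+1},\eta v_{t+1}\rangle\ge0$ for all $t\ge0$, and (a) follows by Cauchy--Schwarz. The subgradient inequality at $u_{t+1}$ gives
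\begin{equation}\label{eq:drop}
F(u_t)\ge F(u_{t+1})+\eta\|v_{t+1}\|^2 .
\end{equation}
Summing over $t$ and using (a) proves (b).

For (c), expand $u_t-u=(u_{t+1}-u)+\eta v_{t+1}$ and use the subgradient inequality at $u_{t+1}$ once more:
\begin{equation}\label{eq:distance}
\|u_t-u\|^2\ge\|u_{t+1}-u\|^2+2\eta\,(F(u_{t+1})-F(u))+\eta^2\|v_{t+1}\|^2 .
\end{equation}
Define
\[
L_t:=t^2\eta^2\|v_t\|^2+2t\eta\,(F(u_t)-F(u))+\|u_t-u\|^2 .
\]
Bounding its three terms from below by (a), \eqref{eq:drop} and~\eqref{eq:distance} respectively gives $L_t\ge L_{t+1}$. Put $\tau=\eta T$. Since $F(u_T)-F(u)\ge\langle v,u_T-u\rangle$, we get
\[
\|u_0-u\|^2=L_0\ge L_T\ge\tau^2\|v_T\|^2+\|u_T-u+\tau v\|^2-\tau^2\|v\|^2,
\]
which proves (c).
\end{proof}

\begin{claim}\label{claim:track}
Fix $s_0,u_0\in\R^n$. Let $s_{t+1}=s_t-\eta\gamma_t$, where $\|\gamma_t\|^2\le n$ and the expectation of $\gamma_t$ given the past lies in $\partial F(s_t)$. Let $(u_t)$ be the proximal sequence from $u_0$ with the same step. Then
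\[
\E\|s_T-u_T\|^2\le\|s_0-u_0\|^2+\eta^2nT .
\]
\end{claim}
\begin{proof}
Let $a=s_t-u_{t+1}$, which is determined before $\gamma_t$ is drawn. We have $s_{t+1}-u_{t+1}=a-\eta\gamma_t$ and $s_t-u_t=a-\eta v_{t+1}$. Therefore
\[
\|s_{t+1}-u_{t+1}\|^2-\|s_t-u_t\|^2=-2\eta\langle\gamma_t-v_{t+1},a\rangle+\eta^2\big(\|\gamma_t\|^2-\|v_{t+1}\|^2\big).
\]
By monotonicity, the inner product has nonnegative conditional expectation. The last term is at most $\eta^2n$. Summing over $t$ proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:descent}]
Let $s^{(j)}$ be the iterate at the end of phase $j$, with $s^{(0)}=0$. Run the proximal sequence from $s^{(j-1)}$ with step $\eta_j$ for $T$ steps. Call its last point $u^{(j)}$ and its last subgradient $v^{(j)}\in\partial F(u^{(j)})$. Claim~\ref{claim:track}, applied conditionally on the earlier phases, gives $\E\|s^{(j)}-u^{(j)}\|^2\le\eta_j^2nT$. Since $\eta_{j-1}\le2\eta_j$, it follows that
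\begin{equation}\label{eq:close}
\E\|s^{(j-1)}-u^{(j-1)}\|^2\le4\eta_j^2nT\qquad\text{for }2\le j\le J.
\end{equation}

By Claim~\ref{claim:prox}(b), $\|v^{(1)}\|^2\le3\Delta/T$. For $j\ge2$, apply Claim~\ref{claim:prox}(c) with $u=u^{(j-1)}$ and $v=v^{(j-1)}$. Together with~\eqref{eq:close}, this gives $\E\|v^{(j)}\|^2\le\E\|v^{(j-1)}\|^2+4n/T$. Hence
\begin{equation}\label{eq:speed}
\E\|v^{(J-1)}\|^2\le\frac{3\Delta+4n(J-2)}{T}.
\end{equation}

Now let $u'$ be the point reached after $T$ steps of the proximal sequence from $u^{(J-1)}$ with step $\eta_J$. By Claim~\ref{claim:prox}(a), $\|u^{(J-1)}-u'\|\le\eta_JT\|v^{(J-1)}\|$. By Claim~\ref{claim:track} and~\eqref{eq:close}, $\E\|u'-s^{(J)}\|^2\le5\eta_J^2nT$. The displacement during the last phase is
\[
\eta_JT\,\bar\gamma=s^{(J-1)}-s^{(J)}=\big(s^{(J-1)}-u^{(J-1)}\big)+\big(u^{(J-1)}-u'\big)+\big(u'-s^{(J)}\big).
\]
The squared norm of a sum of three vectors is at most three times the sum of their squared norms. Using~\eqref{eq:close} and~\eqref{eq:speed} and dividing by $(\eta_JT)^2$, we conclude that
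\[
\E\|\bar\gamma\|^2\le3\cdot\frac{4n+3\Delta+4n(J-2)+5n}{T}\le\frac{15(\Delta+nJ)}{T}. \qedhere
\]
\end{proof}

\begin{thebibliography}{CEMST96}

\bibitem[Bar98]{Bar98} F.~Barthe. On a reverse form of the Brascamp--Lieb inequality. \emph{Inventiones Mathematicae}, 134, 1998.

\bibitem[BFS90]{BFS90} L.~J. Billera, P.~Filliman, and B.~Sturmfels. Constructions and complexity of secondary polytopes. \emph{Advances in Mathematics}, 83, 1990.

\bibitem[Bre73]{Bre73} H.~Brezis. \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}. North-Holland, 1973.

\bibitem[CEMST96]{CEMST96} K.~L. Clarkson, D.~Eppstein, G.~L. Miller, C.~Sturtivant, and S.-H. Teng. Approximating center points with iterative Radon points. \emph{International Journal of Computational Geometry and Applications}, 6, 1996.

\bibitem[Cha04]{Cha04} T.~M. Chan. An optimal randomized algorithm for maximum Tukey depth. In \emph{SODA}, 2004.

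\bibitem[Che24]{Che24} Y.~Cherapanamjeri. Computing approximate centerpoints in polynomial time. In \emph{FOCS}, 2024.

\bibitem[DFK91]{DFK91} M.~Dyer, A.~Frieze, and R.~Kannan. A random polynomial-time algorithm for approximating the volume of convex bodies. \emph{Journal of the ACM}, 38, 1991.

\bibitem[For02]{For02} J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{Journal of Computer and System Sciences}, 65, 2002.

\bibitem[GKZ94]{GKZ94} I.~M. Gelfand, M.~M. Kapranov, and A.~V. Zelevinsky. \emph{Discriminants, Resultants, and Multidimensional Determinants}. Birkh\"auser, 1994.

\bibitem[GLS88]{GLS88} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem[G\"ul91]{Gul91} O.~G\"uler. On the convergence of the proximal point algorithm for convex minimization. \emph{SIAM Journal on Control and Optimization}, 29, 1991.

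\bibitem[HJ20]{HJ20} S.~Har-Peled and M.~Jones. Journey to the center of the point set. \emph{ACM Transactions on Algorithms}, 17, 2020.

\bibitem[HM13]{HM13} M.~Hardt and A.~Moitra. Algorithms and hardness for robust subspace recovery. In \emph{COLT}, 2013.

\bibitem[JM94]{JM94} S.~Jadhav and A.~Mukhopadhyay. Computing a centerpoint of a finite planar set of points in linear time. \emph{Discrete and Computational Geometry}, 12, 1994.

\bibitem[KPW26]{KPW26} S.~Khanna, A.~Padaki, and E.~Waingarten. Learning partition trees for nearest neighbor search. arXiv:2607.09909, 2026.

\bibitem[KT91]{KT91} J.~T. Kent and D.~E. Tyler. Redescending M-estimates of multivariate location and scatter. \emph{Annals of Statistics}, 19, 1991.

\bibitem[MHVG15]{MHVG15} H.~Mendes, M.~Herlihy, N.~Vaidya, and V.~K. Garg. Multidimensional agreement in Byzantine systems. \emph{Distributed Computing}, 28, 2015.

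\bibitem[MMSS17]{MMSS17} F.~Meunier, W.~Mulzer, P.~Sarrabezolles, and Y.~Stein. The rainbow at the end of the line: a PPAD formulation of the colorful Carath\'eodory theorem with applications. In \emph{SODA}, 2017.

\bibitem[MS10]{MS10} G.~L. Miller and D.~R. Sheehy. Approximate centerpoints with proofs. \emph{Computational Geometry}, 43, 2010.

\bibitem[MTTV97]{MTTV97} G.~L. Miller, S.-H. Teng, W.~Thurston, and S.~A. Vavasis. Separators for sphere-packings and nearest neighbor graphs. \emph{Journal of the ACM}, 44, 1997.

\bibitem[MW13]{MW13} W.~Mulzer and D.~Werner. Approximating Tverberg points in linear time for any fixed dimension. \emph{Discrete and Computational Geometry}, 50, 2013.

\bibitem[Rad46]{Rad46} R.~Rado. A theorem on general measure. \emph{Journal of the London Mathematical Society}, 21, 1946.

\bibitem[Sar16]{Sar16} C.~Saroglou. More on logarithmic sums of convex bodies. \emph{Mathematika}, 62, 2016.

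\bibitem[Ten91]{Ten91} S.-H. Teng. \emph{Points, Spheres, and Separators: A Unified Geometric Approach to Graph Partitioning}. PhD thesis, Carnegie Mellon University, 1991.

\bibitem[Tve66]{Tve66} H.~Tverberg. A generalization of Radon's theorem. \emph{Journal of the London Mathematical Society}, 41, 1966.

\end{thebibliography}

\newpage
\appendix

\section{Omitted Proofs from Section~\ref{sec:exact}}

\subsection{Finite Precision (Proof of Lemma~\ref{lem:precision})}\label{app:precision}

By~\eqref{eq:simplex}, we can compute an integer $k$, polynomial in the bit lengths of $G$ and $w$, such that $\vol K(w)\ge2^{-k}$ and $K(w)$ lies in the ball of radius $2^k$ about the origin. The set $W$ is a union of at most $2^n$ hyperplanes. The part of the ball within distance $2^{-b}$ of one hyperplane has volume at most $2^{1-b}\cdot2^{(k+1)(m-1)}$. So a uniform $y^\star\in K(w)$ is within distance $2^{-b}$ of $W$ with probability at most $2^{n+(k+1)m-b}$. We take $b=n+(k+1)m+\lceil\log_2(2/\rho)\rceil$, which makes this probability at most $\rho/2$.

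Generate $y$ by Fact~\ref{fact:sampling} with parameters $\rho/2$ and $b$. With probability at least $1-\rho$, we have $\|y-y^\star\|\le2^{-b}$ and $y^\star$ is at distance greater than $2^{-b}$ from $W$. In that event, $y^\star$ lies in one of the cones $C_S$ of Claim~\ref{claim:triangulation}. The boundary of $C_S$ is contained in $W$, so $y\in C_S$ as well. Hence $\Round(w,y)=\Round(w,y^\star)$. \qed

\subsection{Perturbation (Proof of Lemma~\ref{lem:perturb})}\label{app:perturb}

Let $\tilde p_i=p_i+\tau\cdot(i,i^2,\ldots,i^d)$. For any $D$ distinct indices, the determinant of the vectors $(\tilde p_i,1)$ is a polynomial in $\tau$ with integer coefficients. It is nonzero, because the coefficient of $\tau^d$ is a Vandermonde determinant up to sign. The absolute values of its coefficients sum to at most $H:=D!\,(R+n^d)^d$. For $0<\tau<1/H$, the nonzero term of lowest degree is larger in absolute value than all other terms together, so the determinant does not vanish. We take $\tau=\delta/(4n^dH)$. This number has polynomial bit length and gives $\|\tilde p_i-p_i\|_\infty\le\delta/4$. \qed

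\subsection{Common Point (Proof of Lemma~\ref{lem:common})}\label{app:common}

By Helly's theorem, we may assume that $T\le D$. Consider the linear program that minimizes $r$ over $r\in\R$, $z\in\R^d$ and $(\lambda_{t,i})_{t\in[T],\,i\in B_t}$, subject to
\[
\lambda_{t,i}\ge0,\qquad\sum_{i\in B_t}\lambda_{t,i}=1,\qquad\Big\|z-\sum_{i\in B_t}\lambda_{t,i}\,p_i\Big\|_\infty\le r\qquad\text{for all }t\in[T].
\]
It has $N\le D(n+1)\le2n^2$ variables, and all its coefficients are integers of absolute value at most $R$. The feasible region contains no line and $r\ge0$ on it, so the optimum is attained at a vertex. By Cramer's rule, the optimal value is a rational number with denominator at most $N!\,R^N\le1/\delta$. It is therefore either $0$ or at least $\delta$. By assumption it is less than $\delta$. So it is $0$, and the hulls have a point in common. \qed

\end{document}
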